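# Zones of Surfaces: The Logarithm is Not Needed

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the zone of a surface $\sigma$ in an arrangement of $n$ hyperplanes in $\mathbb{R}^d$, that is, the set of cells that $\sigma$ meets. If $\sigma$ is a hyperplane, these cells have $O(n^{d-1})$ faces in total. If $\sigma$ is the boundary of a convex set or an algebraic surface of bounded degree, the best bound for $d\ge 3$ has been $O(n^{d-1}\log n)$, due to Aronov, Pellegrini, and Sharir in 1993. It has been open whether the logarithm is needed. We show that it is not: the zone of every such surface has complexity $O(n^{d-1})$ in every fixed dimension, and this is tight. The bound is false for pseudo-hyperplanes. We exploit straightness with a gap inequality that resembles one for terrain visibility graphs.

## 1 Introduction

Many geometric algorithms build or search an arrangement of hyperplanes, and their running time depends on how much of the arrangement lies along a given surface. Let $H$ be a set of $n$ hyperplanes in $\mathbb{R}^d$, with $d$ fixed. $H$ partitions space into relatively open convex *faces*, and this partition is the *arrangement* $\mathcal A(H)$. The faces of dimension $d$ are its *cells*. The *zone* of a set $\sigma$ consists of the cells that meet $\sigma$. Its *complexity* is the number of faces in the closure of a cell, summed over the cells of the zone.

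### 1.1 Previous work

The zone theorem says that the zone of a hyperplane has complexity $O(n^{d-1})$ [11, 14]. In 1993, Aronov, Pellegrini, and Sharir [4] considered convex surfaces and algebraic surfaces of bounded degree, and proved a bound of $O(n^{d-1}\log n)$. Their theorem is used, for example, in range searching [1] and in geometric optimization [9].

Raz [19] removed the logarithm for the part of the zone that lies outside a convex surface, and left the inner part open. To our knowledge, the bound of [4] for the whole zone has not been improved for any $d\ge3$.

### 1.2 Pseudo-lines

In the plane, Edelsbrunner et al. [13] showed that the zone of a convex curve has complexity $O(n\alpha(n))$, where $\alpha$ is the inverse Ackermann function (see also [6]). For pseudo-lines this is tight [18], because of the Davenport–Schinzel sequences of Hart and Sharir [17]. Nivasch [18] showed that these particular sequences cannot all be realized by chords of a circle.

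Now take the product of a pseudo-line example with $d-2$ families of parallel hyperplanes. The zone of the resulting cylinder has complexity $\Omega(n^{d-1}\alpha(n))$. Any proof of an $O(n^{d-1})$ bound must therefore use straightness.

### 1.3 Gap inequalities for terrains

Ameer, Gibson-Lopez, Krohn, Soderman, and Wang [3] separated terrains from pseudo-terrains in two steps. First, once the x-coordinates are fixed, "over" and "under" conditions are linear in the heights. A Farkas combination eliminates the heights and leaves an inequality among horizontal gaps. Second, interleaved copies of that inequality cannot all hold.

Our planar argument resembles these two steps, but has an extremal purpose: we show that a gap inequality cannot hold too many times.

### 1.4 Our contribution

Our main result is that curved surfaces obey the same bound as hyperplanes.

**Theorem 1.** *Let $d\ge3$, and let $\sigma\subset\mathbb{R}^d$ be the boundary of a convex set, or the zero set of a nonzero polynomial of degree at most $\delta$. The zone of $\sigma$ in any arrangement of $n$ hyperplanes has complexity $O(n^{d-1})$. The constant depends only on $d$ and, in the second case, on $\delta$.*

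The bound is tight, since a large sphere meets all $\Theta(n^{d-1})$ unbounded cells of a generic arrangement.

Following [4], call a face *popular* if all cells incident to it are in the zone. The logarithm in [4] arises when counting the edges of popular 2-faces. Such a face is a cell of a line arrangement in its own plane $\pi$. However, it need not meet the curve $\sigma\cap\pi$, because the cells around it may reach $\sigma$ far from $\pi$. So a planar zone bound does not suffice.

We first prove a linear bound for convex curves, which we need as a tool. We then extend it to arbitrary sets of cells, with an error term that measures how far the cells are from the curve. Finally, a rank argument shows that the error terms of all the planes add up to $O(n^{d-1})$.

**Organization of the paper.** Section 2 treats convex curves. Section 3 treats cells that are close to a zone. Section 4 shows that few popular faces are far from the surface, and Section 5 proves Theorem 1. Section 6 lists open problems.

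## 2 Convex curves via linear inequalities

In this section and the next, $L$ is a set of $n$ lines, no two parallel and no three concurrent. The goal of this section is the following lemma.

**Lemma 2.** *Let $\Gamma$ be a finite set of points on a convex curve, none of them on a line of $L$. The cells of $\mathcal A(L)$ that meet $\Gamma$ have $O(n)$ edges in total.*

### 2.1 Occurrences

Keep one point of $\Gamma$ per cell and choose a generic vertical direction. By symmetry we consider only the points on the lower convex hull. Each line crosses this chain at most twice, so there are at most $2n+1$ of them.

Move the points slightly within their cells so that they lie on the graph of a strictly convex $C^1$ function $f$ with $f(x)/|x|\to\infty$, and so that the graph avoids the vertices of $\mathcal A(L)$. We call their x-coordinates *sites*, and write $Z(x)$ for the cell of the site $x$. A line $a$ that crosses the graph does so at x-coordinates $l_a<r_a$, its *foot* and its *end*.

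An edge of $Z(x)$ is a *floor* if the cell is above it and a *ceiling* otherwise. The pair $(a,x)$ is an *occurrence* if $Z(x)$ has a ceiling on $a$ containing a point $q(a,x)$ above the graph. In this case $l_a<x<r_a$.

**Lemma 3.** *All but $O(n)$ edges of the cells $Z(x)$ come from occurrences.*

*Proof.* The floors of $Z(x)$ with slope at most $f'(x)$ form a chain. Discard its first and last edge. A remaining edge, on a line $a$, is the whole part of $a$ above the lines of its two neighbors. These two lines pass below all later points of the graph, so no later cell has a floor on $a$. Thus each line has at most one remaining edge. Floors of larger slope are symmetric.

Now take a ceiling on $a$ that lies to the right of $r_a$ and is not the rightmost ceiling of its cell. It ends on a line $a^+$ of smaller slope, which is above $a$ throughout $(l_a,r_a)$. Every cell $Z(x)$ below $a$ is then below $a^+$, so our edge is the rightmost ceiling on $a$. Each line has at most one such edge. The left side is symmetric. ∎

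**Lemma 4.** *Let $(a,x)$ and $(b,y)$ be occurrences with $l_b<l_a$ and $x,y\in(l_a,\min\{r_a,r_b\})$. Then $r_b<r_a$ and $x\le y$. Moreover, $q(a,x)$ is left of $a\cap b$ and $q(b,y)$ is right of it.*

*Proof.* Both cells are below both lines. The height difference $b-a$ is therefore positive at $q(a,x)$ and negative at $q(b,y)$. It is also positive on $[l_b,l_a]$, so it is decreasing. This gives the last claim. The difference is then negative at $r_b$, which gives $r_b<r_a$.

Consider the convex region above the graph and below both lines. Join the graph points at $x$ and $y$ to $q(a,x)$ and $q(b,y)$ respectively. If $y<x$, the endpoints of these segments interleave on the boundary of the region, so the segments cross. But they run through different cells. ∎

In particular, we have the following property.

**(P)** There are no occurrences $(b,y)$, $(a,x)$ with $l_b<l_a<y<x<r_b$.

### 2.2 Fans

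We organize the occurrences along a binary tree, in the spirit of the path compressions of [17]. Sort the feet, ends, and sites, and call them *positions*. Make them the leaves of a complete binary tree, padded to a power of two. A *block* is the set of leaves below a node.

For an occurrence $e=(a,x)$, let $D(e)$ be the smallest block containing $l_a$ and $x$. Let $\mathrm{top}(a)$ be the smallest block containing $l_a$ and $r_a$. After reflecting the picture and the tree if necessary, at least half of the occurrences have $x$ in the left half of $\mathrm{top}(a)$. We keep only these. So $l_a$ is in the left half of $D(e)$, $x$ is in its right half, and $r_a\notin D(e)$. The *fan* of a block $D$ is the set of occurrences with $D(e)=D$.

At each site, discard the occurrence with the leftmost foot. Now a line occurs at most once in each fan. Indeed, suppose that $(a,x)$ and $(a,x')$ are in the fan of $D$ with $x<x'$. The occurrence $(b,x)$ discarded at $x$ has a block containing $D$, so $l_b<l_a<x<x'<r_b$, contradicting (P). Hence the blocks along a line strictly increase.

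Within a fan, write $x_a$ for the site of $a$. Write $b\prec a$, and say that $b$ is *lower* than $a$, if $l_b<l_a$. Lemma 4 and (P) give the following.

**(F1)** If $b\prec a$, then $x_a\le x_b<r_b<r_a$. All later occurrences of $a$ are after $r_b$, and all earlier occurrences of $b$ are before $l_a$.

**(F2)** If $b\prec a\prec c$, then $a$, followed from its foot, meets $c$ before it meets $b$.

If $b\prec a$ and $a$ has a later occurrence $e'$, then (F1) gives $\mathrm{top}(b)\subseteq D(e')\subsetneq \mathrm{top}(a)$. Discard the last occurrence of every line. Then the $i$-th lowest line $b$ in the fan of $D$ has $|\mathrm{top}(b)|\ge 2^i|D|$. Next discard the lowest $\log_2|D|$ occurrences of every fan, which is $O(n)$ occurrences in total. We obtain one more property.

**(F3)** If $e'$ is later than $e$ on the same line, then $|D(e')|\ge|D(e)|^2$.

From now on, $E$ is any set of surviving occurrences, and fans are taken within $E$. Its *cost* $\|E\|$ is the number of its lines plus the sum of $\sqrt{|D|}$ over its nonempty fans. We always have $\|E\|=O(n)$. Call $E$ *cheap* if $|E|=O(\|E\|)$, with an absolute constant. We must show that every $E$ is cheap. To *trim* $E$ is to delete $O(\|E\|)$ occurrences.

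The *span* of $E$ consists of the positions from its first foot to its last end. We will apply projective maps, so we allow $E$ to have other *drawings*. A drawing places the span, in order, on the graph of a strictly convex $C^1$ function $f$, so that the chords satisfy (F2). Properties (P), (F1), and (F3) do not depend on the drawing.

### 2.3 A picky triple of chords

Let $\mu_a$ be the slope of $a$ in a drawing. Call a pair $b\prec a$ *steep* if $\mu_a-\mu_b\ge\mu_b-f'(l_b)$. The next lemma is our gap inequality. For the parabola, it is close to Nivasch's lemma on wide sets [18].

**Lemma 5.** *If $b\prec a\prec c$ and the pair $b\prec a$ is steep, then $l_c-l_a<l_a-l_b$.*

*Proof.* Fix the gaps $d_1=l_a-l_b$ and $d_2=l_c-l_a$. We have three constraints that are linear in the heights and slopes:

$$
\begin{aligned}
f(l_b)+\mu_b(d_1+d_2)-f(l_a)-\mu_a d_2&>0,\\
f(l_a)-f(l_b)-f'(l_b)d_1&\ge0,\\
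\mu_a-2\mu_b+f'(l_b)&\ge0.
\end{aligned}
$$

The first says that $a$ is under $b$ at $l_c$, which follows from (F2). The second is convexity, and the third is steepness. Adding them with multipliers $1,1,d_1$ gives $(\mu_a-\mu_b)(d_1-d_2)>0$. Since $\mu_a>\mu_b$, the lemma follows. ∎

We now show that this inequality cannot hold too often. A *gauge* $\varphi$ is a strictly increasing real function on the span. The x-coordinate and $f'$ are examples. Put $|a|_\varphi=\varphi(r_a)-\varphi(l_a)$. We say that $E$ *rises* in $\varphi$ if every $(a,x)\in E$ satisfies

$$\varphi(x)-\varphi(l_a)\le\varphi(r_a)-\varphi(x).$$

In the next three proofs we identify positions with their $\varphi$-values.

**Lemma 6.** *If $E$ rises in $\varphi$, it can be trimmed so that the following hold.*

*(a) If $x<x'$ are occurrences of $a$, then $\varphi(x')-\varphi(l_a)\ge2(\varphi(x)-\varphi(l_a))$.*

*(b) If $b\prec a$, then $|a|_\varphi\ge4|b|_\varphi$.*

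*Proof.* If $b\prec a$ and $x'$ is a later occurrence of $a$, then

$$x'-x_a>r_b-x_b\ge x_b-l_b>x_a-l_a.$$

So deleting the lowest occurrence of each fan gives (a). Next delete the last three occurrences of each line. Suppose that $b\prec a$ survive, and let $x',x'',x'''$ be the next three occurrences of $a$ before this deletion. Then $|a|_\varphi\ge2(x'''-l_a)\ge8(x'-l_a)$, while $|b|_\varphi\le2(r_b-x_b)\le2(x'-l_a)$. ∎

**Lemma 7.** *Suppose that $E$ rises in $\varphi$, and that $\varphi(l_c)-\varphi(l_a)\le\varphi(l_a)-\varphi(l_b)$ whenever $b\prec a\prec c$. Then $E$ is cheap.*

*Proof.* Trim as in Lemma 6. Call an occurrence in the fan of $D$ *good* if at least $\sqrt{|D|}$ occurrences are higher, and the next lower line exists and has two later occurrences. All but $O(\|E\|)$ occurrences are good.

We use a well-separated pair decomposition of the feet [8]. For $k$ real numbers, this is a family of $O(k)$ pairs of subsets $(A,B)$ with two properties. In each pair, both diameters are at most $\Delta/3$, where $\Delta=\min B-\max A>0$. Any two numbers $u<v$ satisfy $u\in A$ and $v\in B$ for some pair.

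Take a good occurrence of $a$ in the fan of $D$, with neighbors $b\prec a\prec c$. Assign it to a pair with $l_a\in A$ and $l_c\in B$. It suffices to show that no pair is used twice.

Suppose that a good occurrence of $a'$ in the fan of $D'$, with upper neighbor $c'$, uses the same pair. The intervals $[l_a,l_c]$ and $[l_{a'},l_{c'}]$ both contain $[\max A,\min B]$. So the fans differ, and we may assume that $D$ lies in the left half of $D'$. We have

$$l_b\le l_a-\Delta<l_{a'}<l_c<x_b<x_{a'}.$$

By (P), $r_b<x_{a'}$, and hence $r_b\in D'$.

The next occurrence $x'$ of $b$ satisfies $x'\ge x_b+(x_b-l_b)>\min B+2\Delta$. Every line higher than $a'$ has its foot at or before $l_{c'}+(l_{c'}-l_{a'})\le\min B+2\Delta$. So the block of $(b,x')$ contains at least $\sqrt{|D'|}$ feet. By (F3), the following block of $b$ has size at least $|D'|$, and so it contains $D'$. It then contains $r_b$, a contradiction. ∎

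### 2.4 Finding a drawing with steep pairs

A drawing need not be rising or steep. The next lemma splits $E$ into parts that can be repaired by projective maps. A number $\omega$ is a *pole* of $E$ in $\varphi$ if every $(a,x)\in E$ satisfies

$$0<\omega-\varphi(r_a)\le\tfrac12(\omega-\varphi(x)).$$

In that case $E$ rises in the gauge $1/(\omega-\varphi)$. The proof uses a variant of heavy paths [20].

**Lemma 8.** *For every gauge $\varphi$ there are subsets $E_0,E_1,\dots,E_k$ of $E$ such that $E_0$ rises in $\varphi$, every other $E_j$ has a pole in $\varphi$, and*

$$\sum_{j\ge1}\|E_j\|\le\|E\|,\qquad |E|\le|E_0|+2\sum_{j\ge1}|E_j|+O(\|E\|).$$

*Proof.* Let $E_0$ contain all occurrences that satisfy the rising inequality, and work with the rest. If $a\prec c$ and $x_0$ is an earlier occurrence of $a$, then $x_0<l_c$, so

$$r_a-x_0>(r_a-x_c)+(x_c-l_c)>(r_a-x_c)+(r_c-x_c)>2(r_a-x_a).$$

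Delete the highest occurrence of each fan. Now $r_a-x$ at least halves from each occurrence of $a$ to the next. Delete the first three occurrences and the last occurrence of each line. Then $r_a-l_a\ge8(r_a-x)$ for all that remain.

Take the dyadic intervals of the real line, up to a sufficiently large length, and shift them all by a uniformly random amount. For $e=(a,x)$, let $J(e)$ be the smallest such *grid interval* containing $x$ and $r_a$. With probability at least $1/2$, it exists and has length less than $4(r_a-x)$. Fix a shift for which this holds for at least half of the occurrences, and keep only those. Note that $l_a\notin J(e)$.

The *midpoint* of a block is the first position of its right half. The *champion* of a grid interval is the largest block that has a nonempty fan in the original $E$ and has its midpoint in the interval. Ties are broken by a fixed order.

Each remaining $e=(a,x)$ had a later occurrence, whose block has its midpoint between $x$ and $r_a$. So $J(e)$ has a champion $G(e)$, and $|G(e)|\ge|D(e)|^2$ by (F3). The grid intervals with a given champion $G$ are nested. Let $J^*(G)$ be the largest one.

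Delete $e$ if $l_a\notin J^*(G(e))$. For such an $e$ with $G(e)=G$, the block $D(e)$ contains the first position in $J^*(G)$ and has size at most $\sqrt{|G|}$. These blocks are nested, and a fan has at most $|D|/2$ members. So at most $\sqrt{|G|}$ occurrences are deleted for each $G$, and this step is a trimming.

We claim that $G(e)$ is now constant on lines and on fans. Let $J(a)$ be the smallest grid interval containing $l_a$ and $r_a$. For $e$ on $a$ we have $J(e)\subseteq J(a)\subseteq J^*(G(e))$, so $G(e)$ is the champion of $J(a)$. Next let $b\prec a$, with occurrences $e_b$ and $e_a$. By (F1), $J(e_b)\subseteq J(e_a)$. The interval $J(e_a)$ misses $l_a$ and hence $l_b$, so $J(e_a)\subseteq J(b)$. Both $J(e_b)$ and $J(b)$ have champion $G(e_b)$, and therefore so does $J(e_a)$.

Group the occurrences by champion. Different groups share no line and no fan, so their costs sum to at most $\|E\|$. In one group, let $\omega$ be the midpoint of the champion. Then $|\omega-r_a|<4(r_a-x)$ for every $(a,x)$ in the group.

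Delete the last three occurrences of each line. By halving, each remaining $(a,x)$ had a later occurrence $x'$ with $|\omega-r_a|<r_a-x'$. Thus $\omega>x'$ and $\omega-r_a<r_a-x$. Finally delete the highest remaining occurrence of each fan. Every surviving $b$ had some such $a\succ b$, so $r_b<x'<\omega$ by (F1). Hence $\omega$ is a pole of what is left of the group. ∎

*Proof of Lemma 2.* We use two changes of drawing. If $x<\omega$ on the span, the map

$$(x,y)\mapsto\Big(\frac1{\omega-x},\frac y{\omega-x}\Big)\tag{1}$$

gives a graph with slope $f(x)+(\omega-x)f'(x)$. If $f'<\omega$ on the span, the map

$$(x,y)\mapsto(\omega x-y,\;x)\tag{2}$$

gives a graph with slope $1/(\omega-f'(x))$. In both cases the new x-coordinate and the new slope strictly increase with $x$. Both maps preserve the order of points along chords, so they produce drawings. We show in three steps that $E$ is cheap.

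*Step 1: $E$ rises in both $x$ and $f'$.* Trim so that Lemma 6(b) holds for both gauges. Then keep every other occurrence of each fan, starting with the lowest. Any remaining pair $b\prec a$ had a line $b'$ between them.

Subtract a linear function so that $f'(l_b)=0$. Then $0\le\mu_b\le|b|_{f'}$. On $[l_a,r_a]$ we have $f'\ge0$, and on $[r_{b'},r_a]$ we have $f'\ge|b'|_{f'}\ge4|b|_{f'}$. The latter interval has length at least $|a|_x-|b'|_x\ge\frac34|a|_x$. So $\mu_a\ge3\mu_b$, and the pair is steep. Lemmas 5 and 7 show that $E$ is cheap.

*Step 2: $E$ rises in $x$.* Apply Lemma 8 to $f'$. The rising part is cheap by Step 1, so consider a part with a pole $\omega$. After the map (2), it rises in the new slope. Apply Lemma 8 again, to the new x-coordinate $u(x)=\omega x-f(x)$. The rising part is again cheap by Step 1, so consider a part with a pole $\omega'$.

Put $g=\omega'-u$. This function is positive and decreasing, and $g(r_a)\le g(l_a)/2$. After the map (1), the curve consists of the points $(1/g(x),\,x/g(x))$, and our part rises in its x-coordinate $1/g$. We keep writing positions in the original coordinate $x$. The new slope of the chord $a$ is

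$$r_a+|a|_x\,\frac{g(r_a)}{g(l_a)-g(r_a)}\in[\,r_a,\;r_a+|a|_x\,],$$

and the new tangent slope at $l_b$ is $l_b+g(l_b)/|g'(l_b)|>l_b$.

Trim so that Lemma 6(b) holds for $x$. For $b\prec a$, the right side of the steepness condition is at most $2|b|_x$. The left side is at least $r_a-r_b-|b|_x\ge|a|_x-2|b|_x\ge2|b|_x$. So all pairs are steep, and Lemmas 5 and 7 apply. All parts are cheap, and hence so is $E$.

*Step 3: $E$ is arbitrary.* Apply Lemma 8 to $x$. The rising part is cheap by Step 2. Every other part rises in the x-coordinate after the map (1), so it too is cheap by Step 2.

Thus there are $O(n)$ occurrences, and Lemma 3 completes the proof. ∎

## 3 Cells that are close to a zone

Let $\Gamma$ be a finite nonempty set of points, called *anchors*, that avoid the lines of $L$. A cell is *anchored* if it contains an anchor. We assume that for every $R\subseteq L$, the anchored cells of $\mathcal A(R)$ have at most $\kappa|R|$ edges in total. By Lemma 2, this holds with $\kappa=O(1)$ if $\Gamma$ lies on $O(1)$ convex curves. Constants in this section depend only on $\kappa$.

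A *$p$-sample* contains each line independently with probability $p$. For a cell $F$ of $\mathcal A(L)$ and $R\subseteq L$, let $F_R$ be the cell of $\mathcal A(R)$ containing $F$.

The *depth* of $F$ is the least power of two $t\ge2$ such that $F_R$ is anchored with probability at least $1/2$ for a $(1/t)$-sample $R$. If $t\ge2n$, the sample is empty with probability at least $1/2$, so every depth is less than $4n$. Sampling at a lower rate, or from a subset of $L$, can only make $F_R$ more likely to be anchored.

We first show that a few cells of small depth can be anchored by deleting few lines. The moment estimate in the proof is the standard exponential decay argument [2, 10, 12].

**Lemma 9.** *Let $L'\subseteq L$ have $n'$ lines, and take $m\ge1$ cells of $\mathcal A(L)$ of depth at most $t$. One can delete $O(\sqrt{tmn'})$ lines from $L'$ so that each of these cells lies in an anchored cell of the remaining arrangement.*

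*Proof.* If $t\ge n'$, delete all lines. Otherwise put $p=1/t$. Clip the plane to a large generic triangle containing all vertices and anchors.

For $R\subseteq L'$, let $S(R)$ be the set of segments that join the lowest vertex of a clipped anchored cell to its other vertices. Then $|S(R)|=O(|R|+1)$. For such a segment $g$, let $K(g)$ be the set of lines of $L'$ that cross its interior.

For $g$ to be in $S(R)$, the at most four lines through its endpoints must be in $R$, and $K(g)$ must avoid $R$. Given these conditions, the event $g\in S(R)$ is preserved when other lines are removed from $R$. Comparing samples of rates $p$ and $p/2$ therefore gives

$$\Pr\nolimits_p[g\in S(R)]\le16\,e^{-p|K(g)|/2}\,\Pr\nolimits_{p/2}[g\in S(R)].$$

So for a $p$-sample, the expectation of $\sum_{g\in S(R)}|K(g)|^2$ is $O(t^2(1+n'/t))=O(tn')$. With probability at least $1/3$, at least $m/4$ of our cells $F$ have $F_R$ anchored. By Markov's inequality, we can fix such an $R$ for which the sum is $O(tn')$.

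For each of these $F$, choose a point of $F$ in the clipping triangle and an anchor in $F_R$. Each of the two points lies in a triangle spanned by two segments of $S(R)$ at the lowest vertex of the clipped $F_R$. Deleting $K(g)$ for these four segments leaves no line between the two points. We use at most $4m$ distinct segments, so by Cauchy–Schwarz we delete $O(\sqrt{tmn'})$ lines.

Repeat with the remaining cells. The bounds form a geometric series. ∎

A *corner* is a pair $(v,F)$, where $F$ is a cell of $\mathcal A(L)$ and $v$ is a vertex of $F$. A *room* is a cell $Q$ of $\mathcal A(L\setminus B)$ for some specified $B=B(Q)\subseteq L$, together with a *scale* $s(Q)\in\{1,2,4,\dots\}$. Its *weight* is $w(Q)=s(Q)+|B(Q)|$. The room *holds* the corner $(v,F)$ if $F\subseteq Q$, $v$ is a vertex of $Q$, and $F$ has depth at most $2s(Q)$.

The point of the next lemma is that the term $n$ is paid once, and not once per scale.

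**Lemma 10.** *Take a finite family of rooms in which the rooms of each scale are pairwise disjoint. The number of corners that they hold is*

$$O\Big(n+\sum_Q\sqrt{s(Q)}\,w(Q)\Big).$$

*Proof.* We use the following fact twice. Take $m$ disjoint open convex sets, each inside a cell of some $\mathcal A(R)$, and take $k$ edges of $\mathcal A(R)$. Say that a set *touches* an edge if its boundary contains a segment of that edge. The touching graph is planar and bipartite, so there are at most $2(m+k)$ touching pairs.

Assign each corner $(v,F)$ to one room that holds it, and to the line of the edge that leaves $v$ counterclockwise around $F$. A corner is determined by its line and its cell. It is also determined by its line and its room.

Let $K$ be a large constant, and suppose that there are more than $K(n+\sum_Q\sqrt{s(Q)}\,w(Q))$ corners. Repeatedly discard a line with fewer than $K$ corners, or a room with fewer than $K\sqrt{s(Q)}\,w(Q)$ corners, together with those corners. Some corners survive. Let $L'$ be the set of surviving lines and $n'=|L'|$. Let $I_s$ be the number of surviving corners in rooms of scale $s$, and let $W_s$ be the total weight of these rooms. Then $I_s\ge K\sqrt s\,W_s$.

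We first bound each scale separately. Let $R$ be a $p$-sample of $L'$ with $p=1/(2s)$. Count a corner $(v,F)$ of scale $s$, with line $\ell$ and room $Q$, if $\ell\in R$ and $F_{R\setminus\{\ell\}}$ is anchored. This has probability at least $p/2$. In that case $Q\cap F_R$ touches an edge of $\mathcal A(R)$ on $\ell$ that has an anchored cell on at least one side. There are at most $\kappa|R|$ such edges.

The lines of $R$ cut $Q$ into pieces, of which at most $2|B(Q)\cap R|+1$ share a segment with the boundary of $Q$. All pieces of scale $s$ are disjoint. Taking expectations in the touching bound gives

$$\frac p2I_s\le2\Big(\kappa pn'+\sum_{Q}\big(2p|B(Q)|+1\big)\Big),$$

that is, $I_s\le4\kappa n'+8W_s$. For $K\ge16$ it follows that

$$W_s\le\frac{8\kappa n'}{K\sqrt s}.\tag{3}$$

Now we treat all scales together. Delete from $L'$ the lines of $B(Q)$ for every surviving room $Q$. In each such room, pick the cell of one surviving corner. There are at most $W_s/s$ picked cells of scale $s$, and they have depth at most $2s$. Delete the lines that Lemma 9 gives for them. By (3), the total number of deleted lines is

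$$\sum_s\Big(W_s+O\big(\sqrt{W_sn'}\big)\Big)=O(n'/\sqrt K),$$

since $s$ runs over powers of two. For large $K$, a set $L''$ of at least $n'/2$ lines remains. These lines carry at least $Kn'/2$ corners, and every surviving room lies inside an anchored cell of $\mathcal A(L'')$.

Each of these corners gives a different touching pair between a cell $F$ and an edge of an anchored cell of $\mathcal A(L'')$. The cell $F$ shares a segment with the boundary of its room. So the number of such cells is at most $\sum_Q(2|B(Q)|+1)\le2\sum_sW_s\le n'$. The touching bound gives $Kn'/2\le2(n'+\kappa n')$, which is false for large $K$. ∎

We can now bound the complexity of any set $\mathcal F$ of cells of $\mathcal A(L)$. For a $p$-sample $R$, let $M(p)$ be the expected number of cells of $\mathcal A(R)$ that contain a member of $\mathcal F$ and are not anchored.

**Lemma 11.** *The total number of edges of the cells in $\mathcal F$ is*

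$$O\Big(n+|\mathcal F|+\sum_s s^{3/2}M(1/s)\Big),$$

*where $s$ runs over the powers of two with $2\le s<2n$.*

*Proof.* It suffices to count corners. We group the cells into clusters at every scale and turn the clusters into rooms.

Fix $s\ge2$, and let $\mathcal F_s$ consist of the members of $\mathcal F$ of depth greater than $s$. A sample $R$ partitions $\mathcal F_s$ into *clusters* according to $F_R$. For a cluster $P$, let $B(P)$ be the set of lines that separate two of its members. Let $N_s(p)$ be the expected number of clusters for a $p$-sample.

Order $\mathcal F_s$ arbitrarily. The events "$F$ is first in its cluster" and "$F_R$ is not anchored" are both preserved when lines are added to $R$. By Harris's inequality [16], such events are nonnegatively correlated. The second has probability more than $1/2$ at $p=1/s$. Summing over $F$ gives $N_s(1/s)\le2M(1/s)$.

Adding a line $\ell\notin R$ increases the number of clusters by the number of $P$ with $\ell\in B(P)$. So the derivative $N_s'(p)$ is at least the expectation of $\sum_P|B(P)|$. By the mean value theorem, there is $p_s\in[1/(2s),1/s]$ with $N_s'(p_s)\le2sN_s(1/s)$. For a $p_s$-sample we get

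$$\mathbb E\sum_P\big(s+|B(P)|\big)\le6s\,M(1/s).\tag{4}$$

Put $p_1=1$ and $\mathcal F_1=\mathcal F$. Give each line an independent uniform number in $[0,1]$, and let $R_s$ consist of the lines with number at most $p_s$. These samples are nested, and $p_s/p_{s/2}\ge1/4$. The clusters of $\mathcal F_s$ under $R_s$ are the clusters *of scale $s$*.

For each such $P$, form the room $Q(P)$ of scale $s$ that is the cell of $\mathcal A(L\setminus B(P))$ containing $P$. Since $B(P)$ avoids $R_s$, rooms of the same scale are disjoint. The rooms of scale 1 are the members of $\mathcal F$.

Take a corner $(v,F)$ with $F\in\mathcal F_s$, and let $P$ be its cluster of scale $s$. The corner is *clean* at scale $s$ if neither of its lines is in $B(P)$. Then $v$ is a vertex of $Q(P)$. Every corner is clean at scale 1. If it is clean at half the depth of $F$, a room holds it. Otherwise it is *lost* at some scale $s\ge2$, meaning that it is clean at $s/2$ but not at $s$.

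It remains to count lost corners. For an edge $e$ of $\mathcal A(L)$, let $e_s$ be the maximal open interval of its line that contains $e$ and is crossed by no line of $R_s$. Call a corner *lucky* if, for both of its edges $e$ and all $s\ge2$, fewer than $20\log_2s$ lines of $R_{s/2}$ cross $e_s$. As we walk away from $e$, each line of $R_{s/2}$ that we meet is in $R_s$ with probability at least $1/4$, independently. So a corner is unlucky with probability at most $4\sum_{i\ge1}(3/4)^{10i}<1/2$.

Fix a cluster $P$ of scale $s$ and a line $\ell\in B(P)$. Consider the lucky corners of $P$ on $\ell$ that are lost at scale $s$. They all have the same interval $e_s$ on $\ell$, namely the part of $\ell$ in the cell of $\mathcal A(R_s)$ containing $P$. By luckiness, they belong to $O(\log s)$ cells of $\mathcal A(R_{s/2})$, and hence to $O(\log s)$ clusters of scale $s/2$. Each of these clusters has at most two clean corners on $\ell$, because its room has at most two vertices there. So $O(|B(P)|\log s)$ lucky corners of $P$ are lost at scale $s$.

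Together with Lemma 10, this bounds the number of lucky corners by

$$O\Big(n+\sum_{s\ge1}\sqrt s\sum_{P\text{ of scale }s}\big(s+|B(P)|\big)\Big).$$

In expectation at least half of the corners are lucky, so (4) completes the proof. ∎

## 4 Few popular faces are far from the surface

We return to $\mathbb{R}^d$, and begin by putting $\sigma$ and $H$ in general position.

A convex set with empty interior lies in a hyperplane, so it is covered by the algebraic case. For any other convex set, each cell of the zone contains an interior point and an exterior point. Replace the set by a smooth, strictly convex, compact body inside it whose interior contains the chosen interior points. No cell leaves the zone.

In both cases, pick a point of $\sigma$ in each cell of the zone. Add $d+1$ hyperplanes bounding a large simplex whose interior contains these points and meets every face. Then perturb the hyperplanes slightly. The points stay in distinct cells. These cells lose no complexity, because the number of $k$-faces of a polytope is lower semicontinuous in the Hausdorff metric [15, Section 5.3].

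We may therefore assume that any $d$ hyperplanes meet in one point, no $d+1$ have a common point, and no vertex lies on $\sigma$. In the convex case we also assume that no flat of the arrangement is tangent to $\sigma$. For $T\subseteq H$, write $\pi_T$ for the intersection of the hyperplanes in $T$, with $\pi_\emptyset=\mathbb{R}^d$. No such flat is contained in $\sigma$. These properties pass to subsets of $H$, and so do the lemmas of this section.

**Lemma 12.** *Let $U,R\subseteq H$ be disjoint, with $|U|<d$ and $|R|=r$. The total number of connected components of $\sigma\cap\pi_U\cap C$, over all cells $C$ of $\mathcal A(R)$, is $O((r+1)^{d-|U|-1})$.*

*Proof.* In the algebraic case we use a theorem of Basu, Pollack, and Roy [5]. In fixed dimension and for bounded degrees, the sign conditions of $r$ polynomials on a real variety of dimension at most $k$ have $O((r+1)^k)$ connected components in total. Here the variety is $\sigma\cap\pi_U$, and $k=d-|U|-1$.

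In the convex case, let $v$ be a lowest point of the closure of a component, in a generic direction. Let $\pi$ be the intersection of $\pi_U$ with the hyperplanes of $R$ through $v$. By transversality, $v$ is a local minimum of the height on $\sigma\cap\pi$, and it lies in the closure of at most $2^d$ components. The set $\sigma\cap\pi$ bounds a strictly convex body in $\pi$, so it has at most two local minima. Finally, $\pi$ has dimension at least 1, so there are $O((r+1)^{d-|U|-1})$ choices for it. ∎

The next lemma is from [4].

**Lemma 13.** *There are $O(n^{d-1})$ popular faces.*

*Proof.* The zone has $O(n^{d-1})$ cells by Lemma 12, and the arrangement has $O(n^{d-1})$ unbounded faces. Let $v$ be the lowest vertex of a bounded popular face, in a generic direction. Exactly one cell has $v$ as its lowest point, and this cell is incident to the face, so it is in the zone. Each cell arises in this way from at most $2^d$ faces. ∎

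We come to the key lemma of this section. Fix $R\subseteq H$ with $|R|=r$. Let $C$ be a cell of $\mathcal A(R)$, and let $T\subseteq H\setminus R$ have $d-2$ elements. Call $(T,C)$ a *remote pair* if $\pi_T\cap C$ contains a popular 2-face of $\mathcal A(H)$ but is disjoint from $\sigma$.

We bound the number of remote pairs by the number of equations in a linear system. For $d=3$ the argument is close to Bondy's theorem [7]. In general it uses the degree filtration of Varchenko and Gel'fand [21], restricted to $\sigma$.

**Lemma 14.** *There are $O(n^{d-3}(r+1)^2)$ remote pairs.*

*Proof.* Fix $C$. Let $\mathcal T$ be the family of sets $T$ for which $(T,C)$ is remote, and let $X=\sigma\cap C$. For each $h\in H\setminus R$, introduce a variable $y_h$ and label the two sides of $h$ with 0 and 1. Write $y_T=\prod_{h\in T}y_h$, and consider

$$\Phi=\sum_{T\in\mathcal T}c_T\,y_T$$

with unknown real coefficients $c_T$.

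For $v\in X$, obtain $\Phi_v$ from $\Phi$ as follows: whenever $v\notin h$, replace $y_h$ by the label of the side containing $v$. So $\Phi_v$ is a polynomial in the variables of the hyperplanes through $v$. No $\pi_T$ with $T\in\mathcal T$ contains $v$, so $\deg\Phi_v\le d-3$.

For every $U\subseteq H\setminus R$ with $|U|\le d-3$, and every component of $X\cap\pi_U$, pick one point $v$ of the component. Require the coefficient of $y_U$ in $\Phi_v$ to be zero. This is a homogeneous linear system in the $c_T$. We claim that its only solution is zero.

Take a solution, and suppose that $\deg\Phi_v\le i$ for all $v\in X$, where $0\le i\le d-3$. Let $|U|=i$. If $v,v'\in X\cap\pi_U$ and $v'$ is close enough to $v$, then $\Phi_{v'}$ comes from $\Phi_v$ by substituting constants for some variables outside $U$. This does not change the coefficient of $y_U$, since $\Phi_v$ has no monomial of higher degree. So this coefficient is locally constant on $X\cap\pi_U$, and the equations make it zero everywhere. Thus no $\Phi_v$ has a term of degree $i$. By downward induction, $\Phi_v=0$ for all $v\in X$.

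Now let $T\in\mathcal T$, and take a popular 2-face in $\pi_T\cap C$. Its $2^{d-2}$ incident cells lie in $C$, and each contains a point of $X$. So $\Phi$ vanishes on their label vectors. These vectors agree outside $T$ and take all values on $T$. The alternating sum of $\Phi$ over them is $\pm c_T$, because every other monomial of $\Phi$ misses a variable of $T$. Hence $c_T=0$, which proves the claim.

It follows that $|\mathcal T|$ is at most the number of equations. Summing over $C$ and applying Lemma 12, the number of remote pairs is

$$O\Big(\sum_{i=0}^{d-3}n^i(r+1)^{d-i-1}\Big)=O\big(n^{d-3}(r+1)^2\big).\qquad∎$$

**Lemma 15.** *The popular 2-faces have $O(n^{d-1})$ edges and vertices in total.*

*Proof.* Let $|T|=d-2$. The other hyperplanes cut $\pi_T$ in lines in general position. The set $\sigma\cap\pi_T$ lies on $O(1)$ convex curves. In the algebraic case, this follows by separating its linear components and cutting the rest at singular points, inflection points, and vertical tangents.

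For every subset of the lines, pick a point of $\sigma$ in each cell that meets $\sigma$. Translate all these points by a tiny generic vector in $\pi_T$, and use them as anchors. If there are none, use one arbitrary point off the lines. By Lemma 2, Section 3 applies with $\kappa=O(1)$. Moreover, a cell without an anchor is disjoint from $\sigma$.

Apply Lemma 11 to the popular 2-faces in $\pi_T$, and write $M_T$ for the function $M$. Let $R$ be a $(1/s)$-sample of $H$, with $2\le s<2n$. It avoids $T$ with probability at least $2^{-(d-2)}$, independently of $R\setminus T$. When it does, every cell counted by $M_T$ gives a remote pair. By Lemma 14,

$$\sum_TM_T(1/s)=O\big(n^{d-3}\,\mathbb E(|R|+1)^2\big)=O(n^{d-1}/s^2).$$

Now sum Lemma 11 over all $T$. The first terms give $O(n^{d-1})$, and so do the second terms, by Lemma 13. The third terms give $O(n^{d-1}\sum_s s^{-1/2})=O(n^{d-1})$. ∎

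## 5 The zone of a surface

It remains to pass from 2-faces to cells. We use the induction of [4], and include it for completeness.

*Proof of Theorem 1.* For $0\le i\le k\le d$, count the pairs $(G,F)$ where $F$ is a popular $k$-face and $G$ is an $i$-face in its closure. Let $z_{i,k}(m)$ be the maximum of this count over the arrangements of $m$ hyperplanes from $H$. We show by induction on $k\ge2$ that $z_{i,k}(m)=O(m^{d-1})$. The theorem is the case $k=d$.

Lemma 13 handles $i=k$, and Lemma 15 handles $k=2$. Let $k\ge3$, and first suppose that $2\le i<k$.

Take a pair $(G,F)$, and delete one of the $m-d+i$ hyperplanes $h$ that do not contain $G$. The pair extends to a pair $(G',F')$ in the smaller arrangement, and $F'$ is popular there. Two pairs extend to the same $(G',F')$ only if $h$ cuts $G'$ and both halves of $F'$ are popular. In that case $F'\cap h$ is a popular $(k-1)$-face, and $G'\cap h$ is an $(i-1)$-face in its closure. Each such pair of faces arises from at most $d$ choices of $h$. Therefore

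$$(m-d+i)\,z_{i,k}(m)\le m\,z_{i,k}(m-1)+d\,z_{i-1,k-1}(m).$$

Put $\psi(m)=z_{i,k}(m)/\binom m{d-i}$. By the induction hypothesis, $\psi(m)\le\psi(m-1)+O(m^{i-2})$ for $m>d$. Since $i\ge2$, we get $\psi(m)=O(m^{i-1})$, and hence $z_{i,k}(m)=O(m^{d-1})$.

Finally let $i\le1$. Every vertex and edge of $F$ belongs to a 3-face of its closure. By Euler's formula, the number of vertices and edges of a three-dimensional convex polyhedron is at most a constant times the number of its 2-faces. Each 2-face of $F$ belongs to $k-2$ of its 3-faces. So $z_{0,k}(m)+z_{1,k}(m)=O(z_{2,k}(m))=O(m^{d-1})$. ∎

## 6 Conclusions and open problems

The bound for the zone of a surface has carried a logarithmic factor since 1993. We have shown that the worst-case complexity is $\Theta(n^{d-1})$, both for convex surfaces and for algebraic surfaces of bounded degree. The difference from pseudo-hyperplanes comes from one gap inequality, obtained by eliminating heights, a step that resembles the work on terrains [3].

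Several questions remain. Our constants are large. What is the right constant for a sphere in $\mathbb{R}^3$? For algebraic sets of dimension $p<d-1$, the bound in [4] also has a logarithmic factor when $d-p$ is odd. Can that factor be removed? Finally, Section 2 depends on convexity. Is the zone of a plane curve linear if we only know that it crosses each line of the arrangement a bounded number of times?
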